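\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TN}{\mathrm{TN}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\intd}{\,\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\begin{document}

\title[Zero-diminishing transforms beyond P\'olya frequency functions]%
{Zero-diminishing transforms beyond P\'olya frequency functions, and Whitney's theorem in infinite order}
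\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Multiplying the coefficients of a real polynomial by the exponential moments of a P\'olya frequency function cannot increase the number of its real zeros. This is a theorem of Laguerre from 1884, and the Laguerre--Karlin problem asks which other sequences behave in this way. We show that the converse of Laguerre's theorem is false, and that it breaks down at factorial growth: it holds for sequences bounded by $C^{k+1}(2k)!$, whereas every sufficiently small perturbation of $(3k)!$ diminishes zeros. We also prove the tropical rule of signs conjectured by Forsg{\aa}rd, Novikov, and Shapiro. It implies that every positive sequence with $\mu_{k-1}\mu_{k+1} \geq 37\mu_k^2$ diminishes zeros. Finally, we answer a question of Belton, Guillot, Khare, and Putinar: every totally non-negative kernel on a product of subsets of the line is, at its points of continuity, the limit of a sequence of totally positive kernels.
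\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Total positivity and the counting of zeros}

A real kernel on a product of two totally ordered sets is \emph{totally non-negative} ($\TN$) if none of its minors is negative, and \emph{totally positive} ($\TP$) if all of them are positive. A \emph{P\'olya frequency function} is an integrable function $\Lambda$ on $\R$, with positive integral, for which $\Lambda(x-y)$ is a $\TN$ kernel.

These conditions tend to force rigidity. Belton, Guillot, Khare, and Putinar \cite{BGKP} proved that the only functions which preserve all P\'olya frequency functions under composition are the maps $x \mapsto cx$ with $c>0$. Their argument depends on Schoenberg's theorem \cite{S51}, which identifies the reciprocals of the Laplace transforms of such functions with members of the Laguerre--P\'olya class. The present paper is about the limits of this rigidity. We begin with the root-counting property from which the theory arose.

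Let $Z(q)$ be the number of real zeros of a non-zero real polynomial $q$, counted with multiplicity. A sequence $\mu = (\mu_k)_{k \geq 0}$ of positive numbers defines the operator
\[
T_\mu : \sum_k q_k x^k \mapsto \sum_k \mu_k q_k x^k .
\]

\begin{definition}
The positive sequence $\mu$ is \emph{zero-diminishing} if $Z(T_\mu q) \leq Z(q)$ for every non-zero real polynomial $q$. It is a \emph{Laguerre sequence} if $\mu_k = 1/\Phi(k)$ for all $k$, where
\begin{equation}\label{ELP}
\Phi(s) = c\, e^{-\gamma s^2 + \beta s} \prod_j \Bigl(1 + \frac{s}{b_j}\Bigr) e^{-s/b_j},
\end{equation}
with $c>0$, $\gamma \geq 0$, $\beta \in \R$, $b_j > 0$, and $\sum_j b_j^{-2} < \infty$. The product may be finite or empty.
\end{definition}

Equivalently, $\mu$ is zero-diminishing when $(1/\mu_k)$ is a \emph{complex zero decreasing sequence} in the sense of Craven and Csordas \cite{CC95}. By Schoenberg's theorem, the Laguerre sequences are the geometric sequences together with the finite moment sequences $\mu_k = \int_\R e^{ky}\Lambda(y) \intd y$ of P\'olya frequency functions. In the latter case, $T_\mu$ is a convolution in the variable $\log x$.

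Laguerre \cite{Lag} showed that these sequences are zero-diminishing. The problem of determining all zero-diminishing sequences is discussed in Karlin's book \cite[Chapter~7]{Karlin} and now bears the names of both authors; see \cite{CC04} for a survey. The weaker requirement that real-rooted polynomials remain real-rooted was characterized by P\'olya and Schur \cite{PS} for diagonal operators, and by Borcea and Br\"and\'en \cite{BB} for all linear ones. For the Laguerre--Karlin problem, the main results have been partial converses to Laguerre's theorem. Bakan, Craven, Csordas, and Golub \cite{BCCG} proved the converse for sequences of at most exponential growth, and Bakan and Ruscheweyh \cite{BR} proved it under a Carleman condition.

To the best of our knowledge, no positive zero-diminishing sequence outside Laguerre's family has been exhibited. Craven and Csordas singled out the sequences $e^{k^\alpha}$ as a test case \cite{CC04}. Forsg{\aa}rd, Novikov, and Shapiro \cite{FNS} later formulated a tropical form of Descartes' rule of signs, and observed that it would settle this case when $\alpha$ is large enough. They proved their rule in degree at most four, and in every degree with weights that depend on the degree.

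\subsection{Main results}

Our principal result is that Laguerre's theorem has no converse, and that the failure begins at the factorial scale.

\begin{theorem}\label{Tmain}
Let $\mu$ be a positive sequence.
\begin{enumerate}
\item If
\begin{equation}\label{Ebox}
\Bigl| \frac{\mu_k}{(3k)!} - 1 \Bigr| \leq 10^{-3k-2} \qquad \text{for all } k \geq 0,
\end{equation}
then $\mu$ is zero-diminishing. If, moreover, $\mu_k = (3k)!$ for all large $k$ but not for all~$k$, then $\mu$ is not a Laguerre sequence.
\item If $\mu$ is zero-diminishing and $\sum_{k \geq 1} \mu_k^{-1/(2k)} = \infty$, then $\mu$ is a Laguerre sequence. This applies whenever $\mu_k \leq C^{k+1}(2k)!$ for some constant $C$.
\end{enumerate}
\end{theorem}

For example, the sequence $1.01,\ 3!,\ 6!,\ 9!, \ldots$ diminishes zeros, and it is not the moment sequence of any P\'olya frequency function. The errors in~\eqref{Ebox} may be chosen independently of each other. Hence zero-diminishing sequences cannot be described by interpolation in a class of functions that are determined by their values at large integers.

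Part~(2) is a form of the theorem of Bakan and Ruscheweyh, and we do not claim it as new. We include a short proof, because it is this form, with the Carleman condition for the half-line, that shows how little room remains below part~(1).

When the sequence grows faster, one inequality between neighboring terms is enough.

\begin{theorem}\label{Tfast}
Every positive sequence with $\mu_{k-1}\mu_{k+1} \geq 37 \mu_k^2$ for all $k \geq 1$ is zero-diminishing. In particular, for each $\alpha \geq 5/2$ the sequence $(e^{k^\alpha})$ is zero-diminishing, although it is not a Laguerre sequence.
\end{theorem}

We obtain this by the route proposed in \cite{FNS}, after proving the conjecture made there. The \emph{Newton polygon} of a non-zero real polynomial $f = \sum_k a_k x^k$ is the upper boundary of the convex hull of the points $(k, \log|a_k|)$ with $a_k \neq 0$. An index $k$ is a \emph{vertex} of $f$ if the corresponding point is an extreme point of this polygon. Let $S(f)$ be the number of sign changes of $a_k$ as $k$ runs through the vertices in order. Let $Z_+(f)$ be the number of positive zeros, counted with multiplicity.

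\begin{theorem}\label{Ttrop}
For every non-zero real polynomial,
\[
Z_+\Bigl( \sum_k a_k x^k \Bigr) \leq S\Bigl( \sum_k e^{-k^2} a_k x^k \Bigr).
\]
\end{theorem}

The corresponding bound for negative zeros follows on replacing $x$ with $-x$. Counting further points that lie on the edges of the polygon can only increase the right-hand side.

Our last result concerns general kernels. Whitney \cite{Whi} proved that $\TP$ matrices are dense among $\TN$ matrices. This was extended in \cite[Theorem~1.2]{BGKP} to bounded kernels and minors of bounded order, and two questions were left about minors of all orders. Salazar \cite{Sal} has answered the one on P\'olya frequency sequences. We answer the other, \cite[Question~12.3]{BGKP}.

\begin{theorem}\label{Twhitney}
Let $X$ and $Y$ be non-empty subsets of $\R$ and let $K : X \times Y \to \R$ be $\TN$. There is a sequence of real-analytic $\TP$ kernels on $\R \times \R$ that converges to $K$ at every point of $X \times Y$ where $K$ is continuous. If $X = Y$ and $K$ is symmetric, these kernels can be chosen to be symmetric.
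\end{theorem}

\subsection{Contents}

Section~\ref{Sprelim} reduces the zero-diminishing property to a statement about one multiple zero. Section~\ref{Sfactorial} proves Theorem~\ref{Tmain}; its main step is an integral inequality that is uniform in the number of zeros. Section~\ref{Sfast} proves Theorems~\ref{Ttrop} and~\ref{Tfast}, and Section~\ref{Swhitney} proves Theorem~\ref{Twhitney}. These three sections are independent of one another. The final section records what remains open.

\section{Preliminaries and overview}\label{Sprelim}

Throughout, $\theta$ denotes the operator $x\,\mathrm{d}/\mathrm{d}x$, and $q_k$ is the coefficient of $x^k$ in a polynomial~$q$, with $q_k = 0$ for $k<0$. Table~\ref{Table} summarizes the results on sequences.

\begin{table}[h]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
Range & Zero-diminishing sequences & Reference \\ \hline
$\mu_k \leq C^{k+1}(2k)!$ & only Laguerre sequences & Theorem~\ref{Tmain}(2) \\ \hline
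$\mu$ satisfies \eqref{Ebox} & all sequences & Theorem~\ref{Tmain}(1) \\ \hline
$\mu_{k-1}\mu_{k+1} \geq 37\mu_k^2$ & all sequences & Theorem~\ref{Tfast} \\ \hline
\end{tabular}\vspace*{2mm}
\caption{The Laguerre--Karlin problem in three ranges}\label{Table}
\end{table}

We first record how to recognize that a sequence is not of Laguerre's type.

\begin{lemma}\label{Llag}
Two Laguerre sequences that agree for all large $k$ are equal. For a Laguerre sequence, the ratios $\mu_{k-1}\mu_{k+1}/\mu_k^2$ are bounded.
\end{lemma}

\begin{proof}
Since $|\log(1+w) - w| \leq |w|^2/2$ when $\Re w \geq 0$, the function~\eqref{ELP} has an analytic logarithm on $\Re s \geq 0$ which is real on $[0,\infty)$ and is $O(1+|s|^2)$. By Carlson's theorem, an analytic function of polynomial growth on this half-plane that vanishes at all large integers is zero. This gives the first claim. The second holds because $-(\log\Phi)''(s) = 2\gamma + \sum_j (s+b_j)^{-2}$ is bounded on $[0,\infty)$.
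\end{proof}

We use the following classical theorem of P\'olya \cite{Polya}. Suppose $g_0, \ldots, g_s$ are smooth on an interval and, for each $j \leq s$, the Wronskian of $g_0, \ldots, g_j$ has no zero there. Then every non-trivial linear combination of $g_0, \ldots, g_s$ has at most $s$ zeros in the interval, counted with multiplicity.

\begin{proposition}\label{Plocal}
For a positive sequence $\mu$, the following are equivalent.
\begin{enumerate}
\item The sequence $\mu$ is zero-diminishing.
\item If $q \neq 0$ and $Z(q) \leq s$, then $T_\mu q$ does not vanish to order $s+1$ at $x=1$.
\item For every $s \geq 0$ and every polynomial $r$ that is positive on $\R$,
\[
M_s(r) := \det\Bigl( \sum_k k^i \mu_k r_{k-j} \Bigr)_{i,j=0}^s \neq 0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly $(1) \implies (2)$. The $(i,j)$ entry in (3) is the value at $1$ of $\theta^i T_\mu(x^j r)$. Hence, if $M_s(r) = 0$, there is a polynomial $Q \neq 0$ of degree at most $s$ such that $T_\mu(Qr)$ vanishes to order $s+1$ at $1$. As $Z(Qr) \leq s$, this shows $(2) \implies (3)$.

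Now assume (3). Write $q = Qr$, where $Q$ has degree $s = Z(q)$ and $r$ is positive on $\R$, and put $g_j := T_\mu(x^j r)$. At $x = 0$, the Wronskian of $g_0, \ldots, g_j$ equals $\prod_{i \leq j} i!\,\mu_i\, r(0) \neq 0$. At $x_0 \neq 0$, it is a non-zero multiple of $M_j(r(x_0\,\cdot))$, because $T_\mu$ commutes with the substitution $x \mapsto x_0 x$. Since $T_\mu q$ is a non-trivial combination of $g_0, \ldots, g_s$, P\'olya's theorem gives $Z(T_\mu q) \leq s$.
\end{proof}

\section{Zero-diminishing sequences. I. Factorial growth}\label{Sfactorial}

The strategy for Theorem~\ref{Tmain}(1) is as follows. For $\mu_k = (3k)!$, condition (2) of Proposition~\ref{Plocal} can be verified by integrating $q(u^3)$ against a weight that has the same sign changes. We show that the resulting positive integral controls every coefficient of $q$, with a constant that depends neither on the degree of $q$ nor on the number of sign changes. The argument then survives a perturbation of $\mu$.

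\begin{notation}\label{Nsetup}
For a non-zero polynomial $p(t) = c\, t^m \prod_j (1 - t/\zeta_j)$, put
\[
p^\#(t) := |c|\, t^m \prod_j (1 + t/|\zeta_j|).
\]
This function is non-decreasing on $[0,\infty)$, and $\sum_k |p_k| t^k \leq p^\#(t)$ there.

Let $q$ be a real polynomial that is positive immediately to the right of $0$. Let $u_1^3 < \cdots < u_n^3$ be the points of $(0,\infty)$ where it changes sign, with $n = 0$ allowed, and write $q(t) = r(t)\prod_i (1 - t/u_i^3)$. With $\phi(z) := 1 - z + z^2$, define
\[
W(u) := e^{-u} \prod_{i=1}^n (1 - u/u_i), \qquad
V(u) := e^{-u} \prod_{i=1}^n \phi(u/u_i),
\]
and
\[
I := \int_0^\infty q(u^3) W(u) \intd u = \int_0^\infty |q(u^3) W(u)| \intd u > 0 .
\]
\end{notation}

\begin{proposition}\label{Pkey}
With Notation~\ref{Nsetup},
\[
\sum_k 10^{-3k} |q_k| \int_0^\infty u^{3k} |W(u)| \intd u \leq 61\, I .
\]
\end{proposition}

The proof needs two lemmas.

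\subsection{A logarithmic integral}

The first lemma uses Jensen's inequality against harmonic measure, as in Krein's criterion for the indeterminacy of a moment problem \cite{Krein}. The exponent $3$ allows the contribution of each sign change to be computed exactly.

\begin{lemma}\label{Llower}
For every $x > 0$,
\[
I \geq \frac{4\pi}{3}\, x\, r^\#(x^3)\, V(x)^2 .
\]
\end{lemma}

\begin{proof}
The map $\xi \mapsto \xi^{3/2}$ sends the sector $|\arg \xi| < \pi/3$ onto the right half-plane. Under the harmonic measure of this sector at $x$, the two boundary rays are therefore equally likely, and the modulus $u$ of the boundary point has density
\[
p_x(u) = \frac{3}{\pi u} \cdot \frac{y}{1+y^2}, \qquad y := (u/x)^{3/2}.
\]
Write $\E$ for integration against $p_x$. The Poisson formula applies to each of the harmonic functions used below, since each is $O(|\xi|)$ at infinity and has at worst logarithmic singularities on the boundary.

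The functions $\Re \xi$ and $\log|\xi|$ give
\begin{equation}\label{Emean}
\E\, u = 2x \qquad \text{and} \qquad \E \log u = \log x .
\end{equation}
Given a complex number $\zeta \neq 0$, choose $w$ with $w^2 = -1/\zeta$ and $\Re w \geq 0$. The function $1 + w\xi^{3/2}$ has no zero in the sector, and the product of its values at the two boundary points of modulus $u$ is $1 + w^2u^3$. Hence
\begin{equation}\label{Eroot}
\E \log|1 - u^3/\zeta| = \log |1 + w x^{3/2}|^2 \geq \log(1 + x^3/|\zeta|).
\end{equation}
Next, $\phi$ has no zero in the open sector, and for $z>0$ we have
\[
|\phi(z e^{\pm i\pi/3})|^2 = (1-z)^2(1+z+z^2) = |1-z|\,|1-z^3| .
\]
Applying the Poisson formula to $\log|\phi(\xi/u_i)|$ yields
\begin{equation}\label{Ephi}
\E \log \bigl| (1 - u/u_i)(1 - u^3/u_i^3) \bigr| = 2 \log \phi(x/u_i).
\end{equation}
Together, \eqref{Emean}--\eqref{Ephi} show that
\[
\E \log |q(u^3) W(u)| \geq \log\bigl( r^\#(x^3) V(x)^2 \bigr).
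\]
Finally, $\E \log y = 0$ by \eqref{Emean}, and $\E \log(1+y^2) = \log 4$ by the equality in \eqref{Eroot} with $\zeta = -x^3$. Thus $-\E \log p_x = \log(4\pi x/3)$. Jensen's inequality gives
\[
I = \E \frac{|q(u^3)W(u)|}{p_x(u)} \geq \exp\bigl( \E \log|q(u^3)W(u)| - \E \log p_x \bigr),
\]
and the result follows.
\end{proof}

\subsection{A comparison at two scales}

The second lemma is elementary. It treats one sign change at a time, which is why the final constant does not depend on $n$.

\begin{lemma}\label{Lelem}
Let $\chi(y) := y\phi'(y)/\phi(y)$. For all $z \geq 0$,
\begin{align}
|1-z| \Bigl(1 + \frac{z^3}{1000}\Bigr) &\leq \phi\Bigl(\frac{4z}{5}\Bigr) \phi\Bigl(\frac{z}{10}\Bigr) \exp\Bigl( -\frac{z}{10(1+z)} \Bigr), \label{Ecomp}\\
\chi\Bigl(\frac{4z}{5}\Bigr) + \chi\Bigl(\frac{z}{10}\Bigr) &\geq -\frac{6z}{(1+z)^2}. \label{Echi}
\end{align}
\end{lemma}

\begin{proof}
Suppose $z \leq 1$. As $\phi(y) \geq e^{-y}$ for $y \geq 0$, the right side of~\eqref{Ecomp} is at least $e^{-z}$. The left side is at most $e^{-z - z^2/2} e^{z^3/1000} \leq e^{-z}$.

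Suppose $z \geq 1$. Since $1 + z^3/1000 = (1 + z/10)\phi(z/10)$ and $e^{-1/10} > 0.9$, it is enough to check that
\[
0.9\,\phi(4z/5) - (z-1)(1 + z/10) = 0.476 z^2 - 1.62 z + 1.9
\]
is positive. This quadratic has negative discriminant, so \eqref{Ecomp} holds.

We have $\chi(y) = (2y^2 - y)/\phi(y)$. This is non-negative for $y \geq 1/2$, and it is at least $-y$ for $0 \leq y \leq 1/2$. Hence, for $\kappa > 0$,
\[
\chi(\kappa z) \geq -\kappa \Bigl(1 + \frac{1}{2\kappa}\Bigr)^2 \frac{z}{(1+z)^2}.
\]
The constants for $\kappa = 4/5$ and $\kappa = 1/10$ are $2.1125$ and $3.6$, which gives~\eqref{Echi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pkey}]
Let $J$ be the sum to be estimated. For $u>0$, write $z_i := u/u_i$ and set
\[
\Psi(u) := u\, r^\#\Bigl(\frac{u^3}{1000}\Bigr) V\Bigl(\frac{4u}{5}\Bigr) V\Bigl(\frac{u}{10}\Bigr), \qquad
N(u) := \frac{1}{10}\Bigl( u + \sum_i \frac{z_i}{1+z_i} \Bigr).
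\]
Since $q^\#(t) = r^\#(t) \prod_i (1 + t/u_i^3)$, inequality~\eqref{Ecomp} gives
\begin{equation}\label{EJ}
J \leq \int_0^\infty q^\#\Bigl(\frac{u^3}{1000}\Bigr) |W(u)| \intd u \leq \int_0^\infty \Psi(u) e^{-N(u)} \frac{\mathrm{d}u}{u}.
\end{equation}
As $r^\#$ is non-decreasing, $r^\#(u^3/1000)$ is at most the geometric mean of the values of $r^\#(x^3)$ at $x = 4u/5$ and $x = u/10$. Applying Lemma~\ref{Llower} at these two points, we obtain
\begin{equation}\label{EPsi}
\Psi(u) \leq \frac{3}{4\pi} \sqrt{\frac{25}{2}}\; I \leq I .
\end{equation}
Monotonicity of $r^\#$ and inequality~\eqref{Echi} also give
\[
\frac{u\Psi'(u)}{\Psi(u)} \geq 1 - \frac{9u}{10} - 6\sum_i \frac{z_i}{(1+z_i)^2} \geq 1 - 60\, u N'(u).
\]
Thus $\Psi/u \leq \Psi' + 60 N'\Psi$. We insert this in~\eqref{EJ} and integrate by parts. The boundary terms vanish, and $N$ increases from $0$ to $\infty$, so \eqref{EPsi} yields
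\[
J \leq 61 \int_0^\infty \Psi N' e^{-N} \intd u \leq 61\, I . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}(1)]
We verify condition (2) of Proposition~\ref{Plocal}. Suppose, to the contrary, that $q \neq 0$, that $Z(q) \leq s$, and that $T_\mu q$ vanishes to order $s+1$ at $1$. Then
\begin{equation}\label{Evanish}
\sum_k \mu_k q_k P(k) = 0 \qquad \text{for every polynomial $P$ of degree at most $s$}.
\end{equation}
After changing the sign of $q$ if necessary, Notation~\ref{Nsetup} applies, with $n \leq s$. Since
\[
\int_0^\infty u^{3k+j} e^{-u} \intd u = (3k)!\,(3k+1) \cdots (3k+j),
\]
there is a polynomial $P$ of degree $n$ such that $\int_0^\infty u^{3k} W(u) \intd u = (3k)!\,P(k)$ for all $k$. By \eqref{Evanish}, \eqref{Ebox}, and Proposition~\ref{Pkey},
\[
I = \sum_k \bigl( (3k)! - \mu_k \bigr) q_k P(k)
\leq \sum_k 10^{-3k-2} |q_k| \int_0^\infty u^{3k} |W(u)| \intd u \leq 0.61\, I .
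\]
This is impossible, as $I > 0$. Hence $\mu$ is zero-diminishing.

The function $1/\Gamma(3s+1)$ has the form~\eqref{ELP}, so $((3k)!)$ is a Laguerre sequence. The remaining assertion now follows from Lemma~\ref{Llag}.
\end{proof}

\begin{remark}
Termwise products of zero-diminishing sequences are zero-diminishing. Multiplying one of our examples by $\Gamma((a-3)k+1)$ gives, for each $a \geq 3$, a zero-diminishing sequence with $\log \mu_k \sim a k \log k$ that is not a Laguerre sequence.
\end{remark}

\subsection{Rigidity under Carleman's condition}

The method here, polynomial approximation followed by Schoenberg's theorem, goes back to \cite{BCCG, BR}. We need two classical results.

First, let $\nu$ be a measure on $[0,\infty)$ whose moments satisfy $\sum_k \nu_k^{-1/(2k)} = \infty$. Then the polynomials are dense in $L^2(\nu)$. This follows from the theorems of Carleman and M.~Riesz \cite{Akh}, applied to the symmetric measure on $\R$ obtained by the substitution $t = y^2$.

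Second, suppose convolution with a non-zero finite positive measure $L$ on $\R$ does not increase the number of sign changes of any bounded continuous function. Then, by Schoenberg's theorem \cite{S50}, we have $\int e^{sy} \intd L(y) = 1/\Phi(s)$ near the imaginary axis. Here $\Phi$ has the form~\eqref{ELP}, except that the $b_j$ may be non-zero reals of either sign.

\begin{proof}[Proof of Theorem~\ref{Tmain}(2)]
If $q$ is positive on $\R$, then $T_\mu q$ and $x^{-1}T_\mu(xq)$ have no real zeros and are positive at $0$. Thus $\sum_k q_k\mu_k$ and $\sum_k q_k\mu_{k+1}$ are positive. By Stieltjes' theorem, $\mu$ is the moment sequence of a measure $\sigma$ on $[0,\infty)$, and so $T_\mu q(x) = \int q(xt) \intd\sigma(t)$.

Let $g$ be continuous and compactly supported on $[0,\infty)$, with at most $s$ sign changes. We claim that $G(x) := \int g(xt) \intd\sigma(t)$ has at most $s$ sign changes on $(0,\infty)$. Choose a polynomial $Q$ of degree at most $s$ such that $Qg \geq 0$ and every zero of $Q$ is a zero of $g$. Fix $0 < x_0 < \cdots < x_{s+1}$, let $\sigma_j$ be the image of $\sigma$ under $t \mapsto x_jt$, and put $\nu := |Q| \sum_j \sigma_j$.

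The moments of $\nu$ are at most $C^{k+1}(\mu_0 + \mu_{k+s})$. Carleman's condition is preserved by a shift of the index, because $\sum_k a_k = \infty$ implies $\sum_k a_k^{1+s/k} = \infty$ for positive $a_k$. Hence there are real polynomials $h_m$ converging to $\sqrt{g/Q}$ in $L^2(\nu)$. The polynomials $Q\,(h_m^2 + 1/m)$ have at most $s$ real zeros, and their images under $T_\mu$ converge to $G$ at each $x_j$. So the values $G(x_j)$ cannot alternate strictly in sign, which proves the claim.

As $\mu_1 > 0$, we may choose such a function $g$ with $g(0) = 1$, one sign change, and $G(1) < 0$. Then $G(x) \to \mu_0 > 0$ as $x \to 0$ and $G(x) \to \sigma(\{0\})$ as $x \to \infty$. The claim forces $\sigma(\{0\}) = 0$.

We may therefore pass to the variable $y = \log t$. Multiplying by non-negative cutoff functions extends the claim to all bounded continuous functions, so Schoenberg's theorem gives $\int t^s \intd\sigma(t) = 1/\Phi(s)$ near the imaginary axis. The left side is analytic for $\Re s > 0$. Hence $\Phi$ has no positive zeros and $\mu_k = 1/\Phi(k)$ for all $k$.
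\end{proof}

\section{Zero-diminishing sequences. II. A tropical rule of signs}\label{Sfast}

As in Laguerre's proof of Descartes' rule, we remove sign changes with the operators $\theta - \alpha$. We do so only for the sign changes between vertices. The numbers $\alpha$ that occur are separated from one another, so their combined effect on the other coefficients is bounded independently of the degree.

Write $(d)_j := d(d+1)\cdots(d+j-1)$. For $d>0$ and integers $0 < j < n$, put
\[
L_d(n,j) := \frac{(d)_n^{\,j/n}}{(d)_j}.
\]

\begin{lemma}\label{Lgamma}
Let $t = j/n$. If $d_i \geq d + i$ for $i = 0, \ldots, m$, then
\[
\prod_{i=0}^m \frac{d_i + j}{d_i^{\,1-t} (d_i + n)^t} \leq L_d(n,j).
\]
Moreover, $2^{-(1-t)} L_{1/2}(n,j) \leq L_1(n,j)$ when $n = 2$ or $n = 3$.
\end{lemma}

\begin{proof}
Each factor is at least $1$, by the arithmetic--geometric mean inequality. It is decreasing in $d_i$, by the convexity of $1/x$. The product is therefore at most the infinite product with $d_i = d+i$, which equals $\Gamma(d)^{1-t}\Gamma(d+n)^t/\Gamma(d+j) = L_d(n,j)$.

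On taking $n$th powers, the second assertion for $(n,j) = (2,1)$, $(3,1)$, and $(3,2)$ becomes $3/2 \leq 2$, $15/4 \leq 6$, and $25/6 \leq 9/2$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Ttrop}]
Let $f = \sum_k a_kx^k$. In this proof, a vertex means a vertex of $\sum_k e^{-k^2}a_kx^k$, and a \emph{gap} is an interval between consecutive vertices. If $[v,w]$ is a gap of length $n$, and $k = v+j$ with $0<j<n$ and $t = j/n$, then
\begin{equation}\label{Egap}
|a_k| \leq e^{-j(n-j)} |a_v|^{1-t} |a_w|^t .
\end{equation}

Step 1: Reduction to a positivity statement. Let $R(k) := \prod_\alpha (k - \alpha)$, where $\alpha$ runs over the midpoints of the gaps $[v,w]$ with $a_va_w < 0$. By Rolle's theorem applied to $x^{-\alpha}f$, the operator $\theta - \alpha$ lowers $Z_+$ by at most one. It therefore suffices to prove that
\[
R(\theta) f = \sum_k R(k) a_k x^k
\]
has no positive zero. The terms indexed by the vertices are non-zero and have a common sign. Fix $x>0$ and put $A_k := |R(k)a_k|x^k$. We show that the sum of $A_k$ over the vertices exceeds the sum over all other indices.

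Step 2: Sharing the vertex terms. Call a gap \emph{long} if its length is at least $2$. Every non-vertex index with $a_k \neq 0$ lies inside a long gap. For a long gap $[v,w]$, set
\[
(A, d) := \begin{cases} (A_v,\ 1) & \text{if a long gap ends at } v, \\ (2A_v,\ 1/2) & \text{otherwise.} \end{cases}
\]
Define $(B, d')$ from $A_w$ in the same way, according to whether a long gap begins at $w$. The sum of $(A+B)/2$ over all long gaps is at most the sum of the vertex terms. Hence it is enough to prove that
\begin{equation}\label{Eshare}
\sum_{v<k<w} A_k < \frac{A+B}{2}.
\end{equation}

Step 3: The effect of $R$. With $k$, $j$, $n$, and $t$ as in~\eqref{Egap}, consider the factors
\[
\frac{|k-\alpha|}{|v-\alpha|^{1-t}|w-\alpha|^t}.
\]
If $\alpha$ is the midpoint of $[v,w]$, the factor is at most $1$. The midpoints to the left of $v$, taken in order, lie at distances at least $d, d+1, d+2, \ldots$ from $v$. Those to the right of $w$ lie at distances at least $d', d'+1, \ldots$ from $w$. Lemma~\ref{Lgamma} and \eqref{Egap} give
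\[
A_k \leq e^{-j(n-j)} L_d(n,j)\, L_{d'}(n,n-j)\, A_v^{1-t} A_w^t .
\]
For $n = 2$ and $n = 3$ we apply the second part of Lemma~\ref{Lgamma} at each end where $d$ or $d'$ is $1/2$. For $n \geq 4$ we use the first part with $1/2$ at both ends. In all cases,
\[
A_k \leq c_{n,j}\, e^{-j(n-j)} A^{1-t}B^t, \qquad
c_{n,j} := \begin{cases} \dbinom{n}{j} & \text{if } n \leq 3, \\[3mm]
\dfrac{(1/2)_n}{(1/2)_j (1/2)_{n-j}} & \text{if } n \geq 4. \end{cases}
\]
Now $A^{1-t}B^t \leq (1-t)A + tB$ and $c_{n,j} = c_{n,n-j}$. So the left side of~\eqref{Eshare} is at most $\sigma_n (A+B)/2$, where $\sigma_n := \sum_{0<j<n} c_{n,j} e^{-j(n-j)}$.

Step 4: The bound $\sigma_n < 1$. Directly,
\[
\sigma_2 = 2e^{-1} < 0.74, \qquad \sigma_3 = 6e^{-2} < 0.82, \qquad \sigma_4 = 14e^{-3} + \tfrac{35}{3}e^{-4} < 0.92 .
\]
If $n \geq 5$ and $j \leq n/2$, then $m := n-j \geq 3$ and
\[
c_{n,j} = \prod_{i=0}^{j-1} \frac{m + i + 1/2}{i + 1/2} \leq (2m+1)^j .
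\]
The function $(2m+1)e^{-m}$ decreases for $m \geq 1$, and $m \geq 4$ when $j = 1$. Therefore
\[
\sigma_n \leq 2\Bigl( 9e^{-4} + \sum_{j \geq 2} (7e^{-3})^j \Bigr) < 0.71 .
\]
This proves~\eqref{Eshare}, and with it the theorem.
\end{proof}

The passage to Theorem~\ref{Tfast} follows \cite{FNS}. It uses the method of dominant terms, familiar from Hutchinson's criterion for real zeros \cite{Hut}.

\begin{proof}[Proof of Theorem~\ref{Tfast}]
Since $37 > 5e^2$, we may write $1/\mu_k = e^{-k^2}\, 5^{-k^2/2}\, \nu_k$, where $\nu$ is positive and log-concave. Let $q \neq 0$, let $T_\mu q = \sum_k a_kx^k$, and put $h_k := e^{-k^2}a_k$, so that $q_k = 5^{-k^2/2}\nu_kh_k$.

For the vertices $v$ of $h = \sum_k h_kx^k$, choose numbers $x_v > 0$, increasing with $v$, such that $|h_k|x_v^k \leq |h_v|x_v^v$ for all $k$. The numbers $y_v := \nu_v/\nu_{v+1}$ are non-decreasing and satisfy $\nu_ky_v^k \leq \nu_vy_v^v$. At the increasing points $\xi_v := 5^vx_vy_v$, we thus have
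\[
|q_k|\xi_v^k \leq 5^{-(k-v)^2/2}\, |q_v|\xi_v^v \qquad \text{for all } k.
\]
As $2\sum_{j \geq 1} 5^{-j^2/2} < 0.98$, the value $q(\xi_v)$ has the sign of $h_v$. By Theorem~\ref{Ttrop},
\[
Z_+(q) \geq S(h) \geq Z_+(T_\mu q).
\]
The same argument applies to $q(-x)$, and $T_\mu$ does not change the order of vanishing at $0$. Hence $\mu$ is zero-diminishing.

For $\alpha \geq 5/2$, the second difference $(k+1)^\alpha - 2k^\alpha + (k-1)^\alpha$ increases to infinity with $k$, and its first value is $2^\alpha - 2 > 3.65 > \log 37$. So $(e^{k^\alpha})$ is zero-diminishing, and by Lemma~\ref{Llag} it is not a Laguerre sequence.
\end{proof}

\section{Whitney's approximation theorem in infinite order}\label{Swhitney}

We use Whitney's theorem \cite{Whi} in the form recorded in \cite[Section~4]{BGKP}: every $\TN$ matrix is a limit of $\TP$ matrices, which may be taken symmetric if the given matrix is. The plan is to apply it infinitely often, raising the rank by one each time. Dividing the minors by Vandermonde determinants makes their positivity an open condition, so that later steps need not undo earlier ones.

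\begin{proposition}\label{Pcompact}
Every continuous $\TN$ kernel $L$ on $[0,1]^2$ is a uniform limit of $\TP$ kernels on $[0,1]^2$ that extend to entire functions. If $L$ is symmetric, these may be chosen symmetric.
\end{proposition}

\begin{proof}
Let $b_i^N(x) := \binom{N}{i}x^i(1-x)^{N-i}$ be the Bernstein polynomials. The kernel $(x,i) \mapsto b_i^N(x)$ is $\TN$ on $[0,1] \times \{0, \ldots, N\}$, since on $(0,1)$ it is a rescaled Vandermonde kernel in $x/(1-x)$. For a matrix $A = (a_{ij})_{i,j=0}^N$, put
\[
P_A(x,y) := \sum_{i,j} a_{ij}\, b_i^N(x)\, b_j^N(y), \qquad
D_mP_A(\bx,\by) := \frac{\det( P_A(x_i,y_j) )_{i,j=1}^m}{\Delta(\bx)\Delta(\by)},
\]
where $\Delta(\bx) := \prod_{i<j}(x_j - x_i)$. Then $D_mP_A$ is a polynomial whose coefficients depend continuously on $A$.

We claim that if $A$ is $\TP$ and $m \leq N+1$, then $D_mP_A > 0$ on the closed cube $[0,1]^{2m}$. By the Cauchy--Binet formula,
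\[
D_mP_A(\bx,\by) = \sum_{E,F} \det A_{E,F}\; B_E(\bx) B_F(\by), \qquad
B_E(\bx) := \frac{\det( b_e^N(x_i) )_{i \leq m,\, e \in E}}{\Delta(\bx)},
\]
where $E$ and $F$ run over the $m$-element subsets of $\{0, \ldots, N\}$. Each $B_E$ is a symmetric polynomial that is non-negative on $[0,1]^m$. These polynomials have no common zero: the monomials $1, \ldots, x^{m-1}$ lie in the span of the $b_i^N$, so $\det(x_i^{j-1})/\Delta(\bx) = 1$ is a linear combination of the $B_E$. The claim follows.

Let $\varepsilon > 0$. By Bernstein's approximation theorem and Whitney's theorem, there are $N_0 \geq 1$ and a $\TP$ matrix $A_{N_0}$ of size $N_0+1$ such that $|P_{A_{N_0}} - L| < \varepsilon$ on $[0,1]^2$. Suppose a $\TP$ matrix $A_N$ of size $N+1$ has been chosen. The identity
\[
(N+1)\, b_i^N = (N+1-i)\, b_i^{N+1} + (i+1)\, b_{i+1}^{N+1}
\]
shows that $P_{A_N} = P_{A'}$, where $A' = HA_NH^T$ has size $N+2$ and $H$ is bidiagonal with non-negative entries. Thus $A'$ is $\TN$. By the claim and compactness, any $\TP$ matrix $A_{N+1}$ sufficiently close to $A'$ satisfies
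\begin{align*}
|P_{A_{N+1}} - P_{A_N}| &\leq 2^{-N}\varepsilon && \text{for complex } x, y \text{ with } |x|, |y| \leq N, \\
D_mP_{A_{N+1}} &\geq (1 - 2^{-N})\, D_mP_{A_N} && \text{on } [0,1]^{2m}, \text{ for } m \leq N+1 .
\end{align*}
Whitney's theorem provides such a matrix.

The polynomials $P_{A_N}$ converge to an entire function that is within $2\varepsilon$ of $L$ on $[0,1]^2$. Every minor of the limit is positive, because $\prod_N (1 - 2^{-N}) > 0$. If $L$ is symmetric, each $A_N$ can be chosen symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Twhitney}]
After an increasing real-analytic change of variable from $\R$ onto $(0,1)$, we may suppose that $X, Y \subseteq (0,1)$. Only countably many points of $X$ are isolated in $X$ from the left or from the right. Choose non-empty finite sets $X_1 \subseteq X_2 \subseteq \cdots \subseteq X$ whose union is dense in $X$ and contains all of these points. Choose sets $Y_m$ likewise, with $Y_m = X_m$ in the symmetric case.

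For $a \in X_m$, let $h_a$ be the piecewise linear function on $[0,1]$ with nodes $X_m$ that equals $1$ at $a$, vanishes at the other nodes, and is constant beyond the extreme nodes. Define $h'_b$ for $b \in Y_m$ in the same way. These are linear B-splines, and the kernel $(x,a) \mapsto h_a(x)$ is $\TN$ \cite[Chapter~10]{Karlin}. By the Cauchy--Binet formula,
\[
L_m(x,y) := \sum_{a \in X_m} \sum_{b \in Y_m} K(a,b)\, h_a(x)\, h'_b(y)
\]
is a continuous $\TN$ kernel on $[0,1]^2$.

A point $x \in X$ either is a node for all large $m$, or is approached by nodes from both sides. The same is true in $Y$. Hence, for $(x,y) \in X \times Y$, the number $L_m(x,y)$ is a convex combination of values of $K$ at points that tend to $(x,y)$. So $L_m \to K$ at every point of continuity. It remains to approximate $L_m$ to within $1/m$, using Proposition~\ref{Pcompact}.
\end{proof}

\section{Concluding remarks}

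\subsection{Open questions}

Theorems~\ref{Tmain} and~\ref{Tfast} settle whether Laguerre's sequences are the only positive zero-diminishing ones. They do not list all such sequences, and Proposition~\ref{Plocal}, although exact, involves infinitely many tests. Two constants also remain to be found.

\begin{question}
Let $a_*$ be the supremum of those $a$ for which every zero-diminishing sequence with $\mu_k \leq C^{k+1}(k!)^a$ for some $C$ is a Laguerre sequence. Theorem~\ref{Tmain} gives $2 \leq a_* \leq 3$. What is $a_*$?
\end{question}

\begin{question}
What is the least constant that can replace $37$ in Theorem~\ref{Tfast}? If it is at most $e^2$, then $(e^{k^\alpha})$ is zero-diminishing in the remaining range $2 < \alpha < 5/2$ as well.
\end{question}

\subsection*{List of symbols}

\begin{itemize}
\item $Z(q)$ and $Z_+(q)$: the numbers of real zeros and of positive zeros of $q$, with multiplicity.
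\item $T_\mu$: the operator $x^k \mapsto \mu_kx^k$.
\item $\theta$: the operator $x\,\mathrm{d}/\mathrm{d}x$.
\item $S(f)$: the number of sign changes along the vertices of the Newton polygon of $f$.
\item $p^\#$, $\phi$, $W$, $V$, $I$: see Notation~\ref{Nsetup}.
\end{itemize}

\end{document}
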